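\documentclass[10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\red}{\mathrm{red}}

\title{\bf Formal threefolds without semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

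\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field with perfect residue field of characteristic $p>0$. We construct a regular hypersurface in $\Spec\cO_K[[t,y,z]]$, with reduced closed fiber and smooth generic fiber, which has no semistable model over any finite extension of $K$. For odd $p$ it has no log canonical reduction either. Over $\Z_2$, semistable reduction fails for almost every deformation of the pinch point. The obstruction is the dimension of the span of an orbit of a Cartier operator.
\end{abstract}

\tableofcontents

\section{Introduction}

In residue characteristic $0$, a degeneration can always be brought to the simplest possible form after a finite extension of the base.

\begin{theorem}[Kempf, Knudsen, Mumford, Saint-Donat, \cite{KKMS}]\label{kkms}
Let $K$ be a complete discretely valued field of residue characteristic $0$, and let $X$ be flat and of finite type over $\cO_K$, with smooth generic fiber. Then $X$ has a semistable model over some finite extension of $K$.
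\end{theorem}

The proof consists of an embedded resolution followed by a toric construction. Both steps apply just as well to complete local rings (\cite{Hi}, \cite{Te}), and there are functorial versions over bases of any dimension \cite{ATW}. In residue characteristic $p>0$ the statement is a conjecture. It holds for curves \cite{DM}, and in general up to alterations \cite{dJ}. More is known about resolution. It exists for all excellent threefolds \cite{CP}, and Liu \cite{Liu} makes it explicit for double covers of regular surfaces, with arbitrary residue fields. For varieties of any dimension, Perry and Schreieder \cite{PS} sketch a proof in large characteristic, and report the release of a formal proof in all positive characteristics.

One may therefore hope that a local procedure will give semistable reduction in residue characteristic $p$ too. We show that the local statement is false, already in dimension $3$.

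\begin{definition}\label{def-model}
A \emph{formal germ} over $\cO_K$ is the spectrum $X$ of a flat quotient of some $\cO_K[[x_1,\dots,x_m]]$. Let $L/K$ be a finite extension with uniformizer $\varpi$, and put $X_L=X\times_{\cO_K}\cO_L$. A \emph{model of $X$ over $L$} is a reduced scheme $Y$ with a proper birational morphism $Y\to X_L$. Its closed fiber is $Y_s=V(\varpi)$. The model is \emph{semistable} if $Y$ is regular and $Y_s$ is a reduced divisor with normal crossings.
\end{definition}

\begin{example}
Formal germs of dimension $2$ with smooth generic fiber have semistable models. Epp's theorem \cite{Epp} makes the closed fiber reduced. The germ is then a deformation of a reduced curve singularity, so it is algebraizable \cite{El}, and \cite{DM} applies. Epp's theorem can fail for general excellent rings, when a residue field contains a perfect field transcendental over that of $K$. This does not happen for formal germs.
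\end{example}

Our main result is the following. It is a consequence of Theorem~\ref{main} and Example~\ref{ex-main}.

\begin{theorem}\label{intro}
Let $K$ be a complete discretely valued field with uniformizer $\pi$ and perfect residue field of characteristic $p>0$. Let $X\subset\Spec\cO_K[[t,y,z]]$ be defined by
\begin{equation}\label{eq:intro}
z^p+ty^p=\pi\Big(z+1+\sum_{i\ge0}t^{p^{i^2}}\Big).
\end{equation}
Then $X$ is regular, its closed fiber is integral, and its generic fiber is finite \'etale over that of $\Spec\cO_K[[t,y]]$. But $X$ has no semistable model over any finite extension of $K$.
\end{theorem}

The failure persists under the usual weakenings of semistability. No model has a weakly normal closed fiber, which excludes toroidal models with reduced closed fiber. For odd $p$, no pair $(Y,Y_s)$ is log canonical. Alterations of degree prime to $p$ do not help. On the other hand, a single blowing-up gives $X$ a regular model with normal crossings, of multiplicities $1$ and $p$.

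Here is the mechanism. Consider the equation $z^p+ty^p=\pi(z+c(t))$. To improve the closed fiber along the line $y=z=0$, we absorb the term $\pi c$ into $z^p+ty^p$ by a translation of $y$ and $z$. This costs a $p$-th root of $\pi$, and the linear term $\pi z$ gives back a new constant term. We obtain successively
\[
\pi c,\qquad \pi^{1+1/p}\,\Psi(c),\qquad \pi^{1+1/p+1/p^2}\,\Psi^2(c),\qquad\dots
\]
where $\Psi$ is a Cartier operator. A semistable model appears only at the limit exponent $p/(p-1)$. Let $n$ be the dimension of the space spanned by the reductions of the $\Psi^j(c)$. If $n$ is finite, one extension of degree $p^n$ performs all the steps at once. Conversely, the ramification index of any extension which works is divisible by $p^n$. For \eqref{eq:intro}, $n$ is infinite.
\medskip

When $p=2$, our germs are double covers of a regular threefold, and they comprise all deformations of the pinch point $z^2+ty^2=0$. Over $\Z_2$, those which acquire a semistable model form a set of measure zero (Corollary~\ref{generic}). For every $p$ we also obtain an ideal of $\cO_K[[t,y,z]]$, containing $\pi^2$, which cannot be made invertible on any semistable model (Corollary~\ref{princ}).

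We do not disprove the semistable reduction conjecture for schemes of finite type. For polynomial equations $n$ is finite, because $\Psi$ lowers large degrees. Our results show that a proof of the conjecture must use some finiteness of this kind, which complete local rings do not have (see \S~\ref{sect:alg}).
\medskip

Several ingredients come from earlier work. The invariant $\lambda_L(X)$ below, and its computation by successive translations, are modeled on the multiplicity of \cite{Liu}, \S 2. Exponents accumulating as above go back to Abhyankar \cite{Ab}, and are the difficulty treated by Epp. Kuhlmann \cite{Ku} used the additive polynomial $z^p-z+ty^p$, with similar sequences of approximate solutions, in the model theory of $\F_p((t))$. The finiteness of Cartier orbits of algebraic series is due to Christol \cite{Ch}. Abramovich and Temkin \cite{AT} found a different pathology of the pinch point in characteristic $2$, concerning resolutions which preserve normal crossings.
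\medskip

In \S~\ref{sect:lambda} we define and compute $\lambda_L(X)$. In \S~\ref{sect:models} we relate it to the existence of good models over $L$. Its dependence on $L$ is studied in \S~\ref{sect:var}, where the main theorem is proved. The algebraic case is discussed in \S~\ref{sect:alg}.
\medskip

From now on, $K$ is a \emph{complete discretely valued field}, of any characteristic, with uniformizer $\pi$ and \emph{perfect residue field $k$ of characteristic $p>0$}. The letter $L$ denotes a finite extension of $K$, with uniformizer $\varpi$, residue field $k_L$ and ramification index $e_L$. The valuation $v$ is normalized by $v(\pi)=1$, and $\Gamma_L=v(L^*)=e_L^{-1}\Z$. We extend $v$ to $\cO_L[[t]]$ by taking the minimum over the coefficients.

\section{The invariant \texorpdfstring{$\lambda_L(X)$}{lambda}}\label{sect:lambda}

Fix a series $G\in\cO_K[[t,y,z]]$ and put
\[
F=z^p+ty^p-\pi G,\qquad X=\Spec\cO_K[[t,y,z]]/(F).
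\]
Define $a,b,c\in k[[t]]$ by
\[
G\equiv c+az+by \mod (\pi)+(y,z)^2.
\]
We put $\rho=1/(p-1)$. Then $1+\rho=p\rho\le2$, and for real $\delta$ we have
\begin{equation}\label{eq:rho}
p\delta<1+\delta\iff\delta<\rho .
\end{equation}
We will often use the fact that $\pi$ divides $p$.

\subsection{Definition and first properties}

\begin{lemma}\label{basic}
Let $X$ be as above.
\begin{enumerate}[\rm (1)]
\item The scheme $X_L$ and its closed fiber are integral, and $X_L$ is finite and flat of degree $p$ over $\Spec\cO_L[[t,y]]$.
\item If $a$ is a unit, this cover is \'etale on the generic fiber.
\item If $c$ is a unit, then $X$ is regular. Its blowing-up along $V(y,z)$ is regular, and the closed fiber of the latter has normal crossings, with multiplicities $1$ and $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $F\equiv z^p$ modulo $(\varpi,t,y)$, so the last assertion follows from Weierstrass preparation. The polynomial $z^p+ty^p$ is Eisenstein at $t$ over $k_L[[t,y]]$, so the closed fiber is integral. Hence so is the flat local scheme $X_L$.

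(2) The derivative $\partial_zF=-\pi(\partial_zG-(p/\pi)z^{p-1})$ is $\pi$ times a unit.

(3) Here $G$ is a unit and $\pi=G^{-1}(z^p+ty^p)$ on $X$. So $t,y,z$ is a regular system of parameters. On the two charts of the blowing-up, $\pi$ is a unit times $y^p(t+(z/y)^p)$ and $z^p(1+t(y/z)^p)$ respectively.
\end{proof}

\begin{definition}\label{def-psi}
Each $g\in k[[t]]$ can be written uniquely as $\sum_{0\le i<p}t^ig_i^p$ with $g_i\in k[[t]]$. Put
\[
\Psi(g)=ag_0+bg_1 .
\]
This map is additive and satisfies $\Psi(h^pg)=h\Psi(g)$. Let $U$ be the $k$-vector space spanned by the $\Psi^j(c)$, $j\ge0$, and let
\[
n(X)=\dim_kU\in\N\cup\{+\infty\}.
\]
We say that $X$ is \emph{admissible} if every element of $U$ has the form $g^p+th^p$, that is, if only exponents congruent to $0$ or $1$ modulo $p$ occur in it. When $p=2$ this is automatic.
\end{definition}

The space $U$ is stable by $\Psi$. If some $\Psi^j(c)$ lies in the span of the preceding iterates, that span is stable by $\Psi$ and equals $U$. So $n(X)\ge n$ if and only if $c,\Psi(c),\dots,\Psi^{n-1}(c)$ are linearly independent.

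\begin{definition}\label{def-lambda}
A \emph{center} over $L$ is a pair $(y_*,z_*)$ of elements of $\cO_L[[t]]$ of valuation at least $1/p$. We write $F_*=F(t,y_*,z_*)\in\pi\cO_L[[t]]$, and define
\[
\lambda_L(X)=\sup v(F_*)\in[1,+\infty],
\]
the supremum being taken over all centers over $L$.
\end{definition}

Both $n(X)$ and $\lambda_L(X)$ refer to the given equation $F$. Clearly $\lambda_L(X)$ does not decrease when $L$ grows. For a center $(y_*,z_*)$, put $y'=y-y_*$ and $z'=z-z_*$. Expanding, we get
\begin{equation}\label{eq:taylor}
F=z'^p+ty'^p+F_*+\pi H,\qquad H\in(y',z'),
\end{equation}
and $H\equiv-(az'+by')$ modulo $(\varpi)+(y',z')^2$.

\begin{lemma}\label{estimate}
Let $(y_*,z_*)$ be a center with $\lambda:=v(F_*)<1+\rho$. Let $\cO_L[[t,y,z]]\to V$ be a homomorphism to a discrete valuation ring whose valuation $w$ induces $v$ on $\cO_L[[t]]$. Suppose that $\lambda/p$ is not a value of $w$, and that $t$ is not a $p$-th power in the residue field of $V$. Then $w(F)\le\lambda$.
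\end{lemma}

\begin{proof}
Let $\delta=\min\{w(y'),w(z')\}\in[0,+\infty]$. The hypothesis on $t$ gives $w(z'^p+ty'^p)=p\delta$. As $p\delta\ne\lambda$, we obtain
\[
w(z'^p+ty'^p+F_*)=p\delta_0,\qquad\text{where }\delta_0=\min\{\delta,\lambda/p\}<\rho .
\]
By \eqref{eq:rho}, $p\delta_0<1+\delta_0\le w(\pi H)$. Therefore $w(F)=p\delta_0\le\lambda$.
\end{proof}

\subsection{Algorithm for computing \texorpdfstring{$\lambda_L(X)$}{lambda}}

Consider the ideals $\fa=\{v\ge1/p\}$ and $\fb=\{v\ge\rho\}$ of $\cO_L$. We have $\fa^2\subseteq\fb$ and $p,\pi\in\fb$. So $B=\cO_L/\fb$ is a finite $k$-algebra, even in mixed characteristic, and
\[
\cO_L[[t]]/\fb\cO_L[[t]]=B\otimes_kk[[t]].
\]
A tilde will denote any lifting from $k$ to $\cO_K$, or from $k[[t]]$ to $\cO_K[[t]]$. Take a finite family of pairs $(\beta_i,u_i)$ with $\beta_i\in\fa$ and $u_i=g_i^p+th_i^p\in k[[t]]$. It defines a center
\begin{equation}\label{eq:center}
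z_*=\sum_i\beta_i\tilde g_i,\qquad y_*=\sum_i\beta_i\tilde h_i .
\end{equation}
Every center has this form, as we see by taking for the $\beta_i$ a basis of $\fa$ over $\cO_K$.

\begin{lemma}\label{formula}
For the center \eqref{eq:center}, the class of $F_*/\pi$ in $B\otimes_kk[[t]]$ is
\begin{equation}\label{eq:class}
\sum_i(\beta_i^p/\pi)\otimes u_i-\sum_i\beta_i\otimes\Psi(u_i)-1\otimes c .
\end{equation}
It vanishes if and only if $v(F_*)\ge1+\rho$.
\end{lemma}

\begin{proof}
The mixed terms in the expansions of $z_*^p$ and $y_*^p$ have coefficients in $p\fa^p\subseteq\pi\fb$. So the class of $(z_*^p+ty_*^p)/\pi$ is the first sum. Since $\fa^2$ and $\pi\cO_L$ are contained in $\fb$, the class of $G(t,y_*,z_*)$ is $1\otimes c+\sum_i\beta_i\otimes(ag_i+bh_i)$. The last assertion is the definition of $\fb$.
\end{proof}

The proof of the next proposition is an algorithm. Starting from $(0,0)$, it improves the center until $v(F_*)$ reaches $1+\rho$ or leaves $p\Gamma_L$.

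\begin{proposition}\label{algo}
Suppose that $X$ is admissible and that $\lambda_L(X)<1+\rho$. Then $\lambda_L(X)$ is attained by a center, and $\lambda_L(X)\notin p\Gamma_L$.
\end{proposition}

\begin{proof}
Among the centers \eqref{eq:center} with all $u_i\in U$, choose one for which $\lambda=v(F_*)$ is maximal. This is possible because $\Gamma_L$ is discrete, and we have $1\le\lambda<1+\rho$. The class \eqref{eq:class} belongs to $B\otimes_kU$. Write it as $\sum_j\alpha_j\otimes u'_j$, with $\alpha_j\in\cO_L$ and with $u'_j\in U$ linearly independent over $k$. Then $\min_jv(\alpha_j)=\lambda-1$.

Suppose that $\lambda\in p\Gamma_L$. As $k_L$ is perfect, there are $\beta'_j\in\cO_L$ such that
\[
v(\beta'_j)\ge\lambda/p,\qquad v(\alpha_j+\beta_j'^p/\pi)>\lambda-1 .
\]
By admissibility we may add the pairs $(\beta'_j,u'_j)$ to our family. The class \eqref{eq:class} becomes
\[
\sum_j(\alpha_j+\beta_j'^p/\pi)\otimes u'_j-\sum_j\beta'_j\otimes\Psi(u'_j).
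\]
By \eqref{eq:rho} we have $\lambda/p>\lambda-1$. So the new center has $v(F_*)>\lambda$, a contradiction. Thus $\lambda\notin p\Gamma_L$.

Finally, evaluation at an arbitrary center is a homomorphism $\cO_L[[t,y,z]]\to\cO_L[[t]]_{(\varpi)}$ to which Lemma~\ref{estimate} applies. Hence $\lambda_L(X)=\lambda$.
\end{proof}

\section{Models over a fixed extension}\label{sect:models}

In this section $L$ is fixed. An \emph{alteration} of $X_L$ is an integral scheme $Y$ with a proper, surjective and generically finite morphism $Y\to X_L$. We denote by $\p=(\varpi,y,z)$ the generic point of the singular line of the closed fiber of $X_L$. It has codimension $2$ in $X_L$, and its residue field is $k_L((t))$.

\subsection{Weakly normal rings}

\begin{definition}
A noetherian $\F_p$-algebra $R$ is \emph{weakly normal} if it is reduced and if every element $f$ of its total ring of fractions with $f^p\in R$ belongs to $R$. A scheme is weakly normal if its local rings are.
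\end{definition}

For reduced $R$, the condition says that Frobenius is injective on $\Frac(R)/R$. It is therefore stable by localization, and can be tested at closed points.

\begin{lemma}\label{wn}
Let $\kappa$ be a perfect field of characteristic $p$, let $P$ be the monoid of lattice points of a strictly convex rational cone, and let $J\subset\kappa[[P]]$ be a radical ideal generated by monomials. If a noetherian local ring $R$ has a flat local homomorphism to $R'=\kappa[[P]]/J$, then $R$ is weakly normal.
\end{lemma}

\begin{proof}
The ring $R\subseteq R'$ is reduced. The map
\[
\sigma\Big(\sum_{m\in P}\alpha_m\chi^m\Big)=\sum_{m\in P}\alpha_{pm}^{1/p}\chi^m
\]
satisfies $\sigma(1)=1$ and $\sigma(h^pg)=h\sigma(g)$. It preserves $J$ because $J$ is radical. Let $f,g,h\in R$ with $h$ a non-zero-divisor and $f^p=h^pg$. Then $f=h\sigma(g)\in hR'\cap R=hR$.
\end{proof}

\begin{example}\label{ex-wn}
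Let $Y$ be an alteration of $X_L$. The residue fields of its closed points are finite over $k$, hence perfect. If $Y$ is regular and $(Y_s)_\red$ has normal crossings, then $(Y_s)_\red$ is weakly normal: apply the lemma with $P=\N^3$.

Call $Y$ \emph{toroidal} if its completed strict local rings at closed points have the form $\widehat{\cO_L^{\rm sh}}[[P]]/(\varpi-\chi^m)$. If $Y$ is toroidal and $Y_s$ is reduced, then $Y_s$ is weakly normal.
\end{example}

\subsection{The case \texorpdfstring{$\lambda_L(X)<1+\rho$}{of small lambda}}

We show that $t$ has a $p$-th root on every branch of the closed fiber through a certain point, but not at the point itself. That point is the center of the following valuation.

\begin{lemma}\label{valuation}
Suppose that $X$ is admissible and that $\lambda_L(X)<1+\rho$. Then the function field of $X_L$ has a discrete valuation $w$ centered at $\p$ whose residue field is purely transcendental over $k_L((t))$.
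\end{lemma}

\begin{proof}
By Proposition~\ref{algo} there is a center with $\lambda:=v(F_*)=\lambda_L(X)\notin p\Gamma_L$. We use the notation of \eqref{eq:taylor}. On $\cO_L[[t,y]]=\cO_L[[t,y']]$ define
\[
w\Big(\sum_if_iy'^i\Big)=\min_i\{v(f_i)+i\lambda/p\},\qquad f_i\in\cO_L[[t]].
\]
The associated graded ring is the polynomial ring over $k_L[[t]]$ in the initial forms of $\varpi$ and $y'$. So $w$ is a discrete valuation. As $\lambda/p$ has order $p$ modulo $\Gamma_L$, its residue field is the rational function field $k_L((t))(\xi)$, where $\xi$ is the class of $F_*/y'^p$.

Extend $w$ to the function field of $X_L$, which has degree $p$ over $\Frac\cO_L[[t,y]]$. The extension is non-negative on $\cO(X_L)$, and we have the relation
\[
z'^p+ty'^p+F_*+\pi H=0 .
\]
If $w(z')<\lambda/p$, then by \eqref{eq:rho} the term $z'^p$ has smaller value than the three others, which is impossible. So $w(z')\ge\lambda/p$, and $w$ is centered at $\p$. Moreover $w(\pi H)\ge1+\lambda/p>\lambda$. Hence the class $\zeta$ of $z'/y'$ satisfies
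\[
\zeta^p=-t-\xi .
\]
The right-hand side is not a $p$-th power in $k_L((t))(\xi)$. The residue degree being at most $p$, the residue field of $w$ is $k_L((t))(\xi,\zeta)=k_L((t))(\zeta)$.
\end{proof}

\begin{proposition}\label{obstruction}
Suppose that $X$ is admissible and that $\lambda_L(X)<1+\rho$. Let $Y\to X_L$ be an alteration of degree prime to $p$. Suppose that $Y$ is regular at the generic points of $Y_s$, and that the multiplicities of $Y_s$ are prime to $p$. (Both conditions hold if $Y_s$ is reduced.) Then there is a point $x\in Y$ above $\p$ such that the local ring $R$ of $(Y_s)_\red$ at $x$ has dimension $1$, has multiplicity at least $p$, and is not weakly normal.
\end{proposition}

\begin{proof}
Let $w$ be given by Lemma~\ref{valuation}. The extension of function fields is separable, so its degree is the sum of the products $e_if_i$ of ramification indexes and residue degrees over the extensions of $w$. Choose an extension with $f_i$ prime to $p$. Then $t$ is not a $p$-th power in its residue field. By properness this extension has a center $x\in Y$. The point $x$ lies above $\p$, and
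\begin{equation}\label{eq:notp}
t\notin k(x)^p .
\end{equation}

Let $\eta$ be a generic point of $Y_s$ specializing to $x$, and let $w_\eta$ be the valuation of $\cO_{Y,\eta}$, normalized by $w_\eta(\pi)=1$. Elements of $\cO_L[[t]]$ not divisible by $\varpi$ are units at $\p$, hence at $\eta$. So $w_\eta$ induces $v$ on $\cO_L[[t]]$. Its value group is $m^{-1}\Gamma_L$, where $m$ is the multiplicity of $Y_s$ at $\eta$. As $p\nmid m$, Proposition~\ref{algo} shows that this group does not contain $\lambda_L(X)/p$. But $F=0$ in $\cO_{Y,\eta}$. Lemma~\ref{estimate} then forces $t\in k(\eta)^p$.

So $t$ has a $p$-th root in $\Frac(R)=\prod_\eta k(\eta)$, and by \eqref{eq:notp} it has none in $R$. Thus $R$ is not weakly normal, and $\dim R\ge1$. The dimension inequality gives $\dim\cO_{Y,x}\le\dim\cO_{X_L,\p}=2$, whence $\dim R=1$.

The normalization $\tilde R$ of $R$ is finite over $R$ by excellence, and it contains $t^{1/p}$. So its residue fields have degree at least $p$ over $k(x)$. The multiplicity of $R$, which is the length of the $R$-module $\tilde R/\m_R\tilde R$, is therefore at least $p$.
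\end{proof}

\subsection{The case \texorpdfstring{$\lambda_L(X)\ge1+\rho$}{of large lambda}}

\begin{proposition}\label{blowup}
Suppose that $a$ is a unit, that $\lambda_L(X)\ge1+\rho$, and that $r=e_L/(p-1)$ is an integer. Then $X$ has a semistable model over $L$, obtained by $r$ blowing-ups along regular curves in the closed fiber.
\end{proposition}

\begin{proof}
Choose a center with $v(F_*)\ge1+\rho=p\rho$. Write $\pi=\epsilon\varpi^{(p-1)r}$ with $\epsilon\in\cO_L^*$, and $F_*=\varpi^{pr}f$ with $f\in\cO_L[[t]]$. For $0\le i\le r$ put
\[
y_i=y'/\varpi^i,\qquad z_i=z'/\varpi^i,\qquad D_i=\Spec\cO_L[[t,y,z]][y_i,z_i].
\]
Let $W_0=D_0$. For $i<r$, let $W_{i+1}\to W_i$ be the blowing-up along
\[
C_i=V(\varpi,y_i,z_i)\simeq\Spec k_L[[t]].
\]
This curve lies in $D_i$ and is closed in $W_i$, and $D_{i+1}$ is the $\varpi$-chart of $W_{i+1}$. For $i\ge1$ the closed fiber of $D_i$ is $\Spec k_L[[t]][y_i,z_i]$. By \eqref{eq:taylor},
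\[
F_i:=\varpi^{-pi}F=z_i^p+ty_i^p+\varpi^{(p-1)(r-i)}H_i+\varpi^{p(r-i)}f,
\]
where $H_i=\epsilon\varpi^{-i}H\in(y_i,z_i)$. For $i<r$, $F_i$ has order exactly $p$ along $C_i$. So $F_i$ is the equation on $D_i$ of the strict transform of $X_L$.

Let $Y\subset W_r$ be the last strict transform. We check semistability at a closed point $x\in Y$. The functions $t$ and $\varpi$ vanish at $x$, and there are three cases.

(1) The point $x$ lies in $D_r$. There $Y_s$ has equation
\[
z_r^p+ty_r^p-\bar\epsilon(az_r+by_r)+\bar f=0 .
\]
As $a$ is a unit, this is smooth over $k_L[[t]]$. So $Y_s$ is regular at $x$, and so is $Y$.

(2) The point $x$ lies in $D_i\setminus C_i$ with $0<i<r$. There $Y_s$ has equation $z_i^p+ty_i^p=0$. Thus $z_i(x)=0$ and $y_i(x)\ne0$. Again $Y_s$ and $Y$ are regular at $x$.

(3) The point $x$ lies above $C_i$ and outside $D_{i+1}$, for some $i<r$. The initial form of $F_i$ shows that $x$ is the point $(y_i:z_i:\varpi)=(1:0:0)$. Put $\zeta=z_i/y_i$ and $\omega=\varpi/y_i$. Then $t,\zeta,\omega,y_i$ is a regular system of parameters of $W_{i+1}$ at $x$, and the equation of $Y$ satisfies
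\[
F_i/y_i^p\equiv t+\zeta^p\mod\omega .
\]
So $Y$ is regular at $x$ with parameters $\zeta,\omega,y_i$, and $\varpi=y_i\omega$.
\end{proof}

\section{Variation of \texorpdfstring{$\lambda_L(X)$}{lambda} under base change}\label{sect:var}

We now determine when $\lambda_L(X)$ can reach the value $1+\rho$.

\subsection{Bounds on the ramification index}

\begin{proposition}\label{lower}
Suppose that $\lambda_L(X)\ge1+\rho$. Then $n(X)$ is finite and $p^{n(X)}$ divides $e_L$.
\end{proposition}

\begin{proof}
Let $n\ge1$ be an integer with $n\le n(X)$. We have to show that $p^n\mid e_L$. Choose a center \eqref{eq:center} for which the class \eqref{eq:class} vanishes. For any $k$-linear form $\ell$ on $k[[t]]$, put
\[
\beta(\ell)=\sum_i\beta_i\,\widetilde{\ell(u_i)^{1/p}}\in\fa,\qquad \ell'(g)=\ell(\Psi(g))^p .
\]
The form $\ell'$ is again $k$-linear. Apply $1\otimes\ell$ to \eqref{eq:class}. As $\beta\mapsto\beta^p/\pi$ is additive from $\fa$ to $B$, we get
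\begin{equation}\label{eq:rec}
\beta(\ell)^p/\pi=\ell(c)+\beta(\ell')\quad\text{in }B .
\end{equation}

The series $c,\dots,\Psi^{n-1}(c)$ are linearly independent. So there is a form $\ell_0$ which takes the value $1$ at $\Psi^{n-1}(c)$ and vanishes at the preceding iterates. Let $\ell_{j+1}=\ell_j'$ and $\theta_j=\beta(\ell_j)$. Then $\ell_j(c)=\ell_0(\Psi^j(c))^{p^j}$, and \eqref{eq:rec} gives the congruences modulo $\fb$
\[
\theta_{n-1}^p/\pi\equiv1+\theta_n,\qquad \theta_j^p/\pi\equiv\theta_{j+1}\quad(0\le j<n-1).
\]
Since $v(\theta_n)>0$, the first one shows that $v(\theta_{n-1})=1/p$. The others show that $v(\theta_j)=(1+v(\theta_{j+1}))/p$ as long as $v(\theta_{j+1})<\rho$. Now $\rho=\sum_{i\ge1}p^{-i}$, so by descending induction
\[
v(\theta_0)=\frac1p+\frac1{p^2}+\dots+\frac1{p^n}.
\]
This element of $\Gamma_L$ has denominator $p^n$.
\end{proof}

\begin{proposition}\label{upper}
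Suppose that $X$ is admissible and that $n=n(X)$ is finite. Then there is a totally ramified extension $L/K$ of degree $p^n$ with $\lambda_L(X)\ge1+\rho$.
\end{proposition}

\begin{proof}
If $n=0$, then $c=0$ and the center $(0,0)$ works over $K$. Let $n\ge1$. The $u_j=\Psi^j(c)$, $0\le j<n$, form a basis of $U$. Write $\Psi(u_{n-1})=\sum_j\gamma_ju_j$ with $\gamma_j\in k$. Put $\beta_{-1}=1$, and consider the equations
\begin{equation}\label{eq:system}
\beta_j^p=\pi(\beta_{j-1}+\tilde\gamma_j\beta_{n-1}),\qquad0\le j<n .
\end{equation}
Their terms of highest degree are the $\beta_j^p$, so they define a free $\cO_K$-algebra of rank $p^n$. Hence they have a solution in $\cO_L$ for some $L$ with $[L:K]\le p^n$. The equations show that $\beta_j\in\fa$. They also show that \eqref{eq:class} vanishes for the family $(\beta_j,u_j)_{0\le j<n}$. So $\lambda_L(X)\ge1+\rho$, and Proposition~\ref{lower} gives $e_L=[L:K]=p^n$.
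\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $X$ be admissible and let $n=n(X)$.
\begin{enumerate}[\rm (1)]
\item Let $L/K$ be a finite extension. Suppose that $n=+\infty$, or that $p^n\nmid e_L$. Let $Y\to X_L$ be any alteration of degree prime to $p$.
\begin{enumerate}[\rm (a)]
\item The closed fiber $Y_s$ is not weakly normal. In particular $Y$ is neither semistable, nor toroidal with reduced closed fiber.
\item If $Y$ is regular and $(Y_s)_\red$ has normal crossings, then some component of $Y_s$ has multiplicity divisible by $p$.
\item If $p$ is odd, the pair $(Y,Y_s)$ is not log canonical.
\end{enumerate}
\item If $n$ is finite and $a$ is a unit, then $X$ has a semistable model over an extension of degree $(p-1)p^n$.
\end{enumerate}
In particular, when $a$ is a unit, $X$ has a semistable model over some finite extension of $K$ if and only if $n$ is finite.
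\end{theorem}

\begin{proof}
(1) By Proposition~\ref{lower} we have $\lambda_L(X)<1+\rho$. Parts (a) and (b) follow from Proposition~\ref{obstruction} and Example~\ref{ex-wn}.

Suppose that $(Y,Y_s)$ is log canonical. Then $Y_s$ is reduced, and Proposition~\ref{obstruction} gives a point of codimension $2$ in $Y$ at which $Y_s$ has multiplicity at least $p$. But the reduced boundary of a log canonical pair on an excellent surface is regular or nodal at each point (\cite{Ko}, Theorem 2.31), so this multiplicity is at most $2$. This proves (c).

(2) Take the field of Proposition~\ref{upper}, adjoin a $(p-1)$-th root of its uniformizer, and apply Proposition~\ref{blowup}.
\end{proof}

\begin{example}\label{ex-main}
Let $X$ be given by \eqref{eq:intro}. Then $a=1$, $b=0$ and
\[
\Psi^j(c)=1+\sum_{i^2\ge j}t^{p^{i^2-j}} .
\]
Every exponent is $0$ or a power of $p$, so $X$ is admissible. These series are pairwise distinct, because the set of squares is not eventually periodic. They have coefficients in $\F_p$, and a finite-dimensional subspace of $k[[t]]$ contains only finitely many elements of $\F_p[[t]]$. So $n(X)=+\infty$. Together with Lemma~\ref{basic} and Theorem~\ref{main}, this proves Theorem~\ref{intro}.

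Over $\Z_2$ we can complete the square. With $x=z-1$, our germ lies on the family of conics
\[
x^2+ty^2=3+2\sum_{i\ge0}t^{2^{i^2}} .
\]
\end{example}

\subsection{Principalization}

The same obstruction appears on a formally smooth scheme, for an ideal supported in the closed fiber.

\begin{corollary}\label{princ}
Suppose that $X$ is admissible and that $n(X)=+\infty$. Let $W$ be a model of $\Spec\cO_K[[t,y,z]]$ over some $L$, on which the ideal $(F,\pi^2)$ becomes invertible. Then $W_s$ is not weakly normal. In particular $W$ is not semistable.
\end{corollary}

\begin{proof}
We may suppose that $W_s$ is reduced. We have $\lambda_L(X)<1+\rho$ by Proposition~\ref{lower}. Let $V$ be the valuation ring composed of the $F$-adic valuation of $\cO_L[[t,y,z]]$ and the valuation of Lemma~\ref{valuation}. Let $x\in W$ be its center. Then $x$ lies above $\p$ and $t\notin k(x)^p$.

The ideal $(F,\pi^2)\cO_{W,x}$ is generated by $F$ or by $\pi^2$. As $\pi^2/F\notin V$, we get $F\in\pi^2\cO_{W,x}$. So $w_\eta(F)\ge2>\lambda_L(X)$ for each generic point $\eta$ of $W_s$ specializing to $x$. As in the proof of Proposition~\ref{obstruction}, Lemma~\ref{estimate} gives $t\in k(\eta)^p$ for all these $\eta$. Hence $\cO_{W_s,x}$ is not weakly normal. The last assertion follows from Lemma~\ref{wn}.
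\end{proof}

\subsection{General deformations of the pinch point}

\begin{corollary}\label{generic}
Suppose that $k$ is finite of characteristic $2$, for instance $\cO_K=\Z_2$. For all $G$ outside a set of Haar measure zero in $\cO_K[[t,y,z]]$, the formal germ
\[
z^2+ty^2=\pi G
\]
has no semistable model over any finite extension of $K$.
\end{corollary}

\begin{proof}
All these germs are admissible. The map $G\mapsto(a,b,c)$ is a continuous surjective homomorphism onto $k[[t]]^3$. By Theorem~\ref{main} and Fubini's theorem, it suffices to fix $(a,b)\ne(0,0)$ and to show that $n(X)=+\infty$ for almost all $c$. If $n(X)$ is finite, then $c$ is killed by one of the countably many operators
\[
T=\sum_{0\le j\le m}\gamma_j\Psi^j,\qquad\gamma_j\in k,\quad\gamma_m=1 .
\]
Suppose that the closed subgroup $\ker T$ has positive measure. Then it is open, so it contains an ideal $(t^N)$. For $g\in(t^N)$ and all $h\in k[[t]]$ we have
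\[
0=T(h^{2^m}g)=\sum_j\gamma_j\Psi^j(g)\,h^{2^{m-j}} .
\]
This polynomial in $h$ has infinitely many roots, hence $\Psi^m(g)=0$.

On the other hand, $\Psi$ is non-zero and $\Psi(h^2g)=h\Psi(g)$, so $\Psi$ extends to a surjective map from $k((t))$ to itself. Thus $\Psi^m(g)\ne0$ for some $g\in k((t))$. Multiplying $g$ by a large power of $t^{2^m}$, we can take $g\in(t^N)$. This is a contradiction.
\end{proof}

\section{The algebraic case}\label{sect:alg}

Suppose that $a,b,c$ are polynomials of degree at most $d$. The polynomials of degree at most $2d$ are stable by $\Psi$, so $n(X)\le2d+1$. If $X$ is admissible and $a(0)\ne0$, a semistable model is found as follows.

\begin{enumerate}[\rm (1)]
\item Compute $c,\Psi(c),\dots$ up to the first relation $\Psi^n(c)=\sum_{j<n}\gamma_j\Psi^j(c)$.
\item Solve the system \eqref{eq:system}, and adjoin a $(p-1)$-th root of a uniformizer of the field so obtained. Call the result $L$.
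\item Translate $y$ and $z$ by the center \eqref{eq:center} attached to the pairs $(\beta_j,\Psi^j(c))$.
\item Blow up the singular line $p^n$ times, as in Proposition~\ref{blowup}.
\end{enumerate}

When $p=2$, Theorem~\ref{main} shows that the degree $[L:K]=2^n$ is the smallest possible. Even for polynomial equations, no finite jet controls this degree.

\begin{example}
For $m\ge0$, let $X_m$ be the formal germ at the origin of the affine hypersurface
\[
z^p+ty^p=\pi(z+1+t^{p^m}).
\]
The space $U$ has basis $1,t,t^p,\dots,t^{p^m}$, so $n(X_m)=m+2$. A semistable model of a neighborhood of the origin pulls back to a semistable model of $X_m$. It can therefore exist only over extensions whose ramification index is divisible by $p^{m+2}$. Yet the equation agrees modulo $t^{p^m}$ with $z^p+ty^p=\pi(z+1)$, whose germ becomes semistable over an extension of degree $p(p-1)$.
\end{example}

\end{document}
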